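# Relaxation of the Asymmetric Exclusion Process: Sharp Rates in Ornstein's Transportation Distance

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines how fast the asymmetric simple exclusion process on the integers approaches equilibrium from a translation invariant initial law. The error is Ornstein's distance, the smallest density of sites that must be edited to obtain an equilibrium configuration. An explicit upper bound is derived for every such law. For data with central limit fluctuations it is of order $t^{-1/3}$, and a matching lower bound holds whenever the long-run variance differs from its equilibrium value. For long-memory data with Hurst index $H$, the exact order is $t^{-(1-H)/(2-H)}$. Two independent equilibrium configurations driven by the same clocks are shown to disagree on a fraction of sites of exact order $t^{-1/3}$. For data with central limit fluctuations, convergence in total variation holds on windows of length $o(t^{2/3})$, and this scale is optimal. The proofs use couplings and allow jumps in both directions.

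## 1 Introduction

The asymmetric simple exclusion process (ASEP) is the standard model of a driven system with a conserved quantity. A configuration $\eta\in\{0,1\}^{\mathbb Z}$ lists the occupied sites. Each particle tries to jump one step to the right at rate $p$, and one step to the left at rate $q$. Jumps onto occupied sites are cancelled. Throughout, $p>q\ge 0$ and time is scaled so that $p-q=1$.

The Bernoulli product measures $\nu_\rho$ are invariant. If the initial law $\mu$ is translation invariant and ergodic with density $\rho$, the law $\mu_t$ at time $t$ converges weakly to $\nu_\rho$ (Andjel, 1981; Mountford, 2001). These results give no rate. A natural measure of the error is Ornstein's (1973) distance:
$$\bar d(\mu,\nu)=\inf\,\mathbb P\big(\eta(0)\neq\zeta(0)\big),$$
where the infimum is over translation invariant couplings of $\eta\sim\mu$ and $\zeta\sim\nu$. For the *symmetric* process on $\mathbb Z$, Bertini, Cancrini and Posta (2021) proved a bound of order $t^{-1/4}$ under summable correlations. The corresponding problem with a drift appears to have been open. There the conservation law is nonlinear, and the self-duality of the symmetric process is lost.

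This paper solves that problem. Let $S_k=\sum_{z=1}^k(\eta(z)-\rho)$ under $\mu$, and define:
$$m(\ell)=\sqrt{\ell}+\Big(\mathbb E\max_{1\le k\le \ell}S_k^2\Big)^{1/2},\qquad r_t(\mu)=\min_{\ell\in\{1,2,\dots\}}\Big\{\frac{m(\ell)}{\ell}+\frac{\ell}{t}\Big\}.\tag{1}$$
The main result is that every translation invariant $\mu$ satisfies:
$$\bar d(\mu_t,\nu_\rho)\le C\,r_t(\mu),\qquad t\ge1,$$
where $C$ depends only on $q$. When $m(\ell)=O(\sqrt\ell)$, the rate is $t^{-1/3}$. It is exact for periodic data and for every irreducible two-state Markov chain that is not i.i.d. The bound is also exact for standard long-memory data.

The coupling that attains the bound is simple: start an equilibrium configuration alongside the data, and drive both with the same clocks. The work lies in showing that most disagreements disappear. This is done by comparing each configuration with a third one, which initially fills the left half-line. The comparison shows that configurations of slightly different densities become ordered, site by site, on long intervals. The data are then trapped between two nearby equilibria.

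## 2 Relaxation under a Conservation Law

This section is informal. It explains what slows down convergence, and where the exponents come from.

### 2.1 Motivating Example: Markov Initial Data

Let $\mu$ be a stationary two-state Markov chain with density $\rho$ and second eigenvalue $\theta\in(-1,1)$. The number of particles in $n$ sites has variance close to:
$$n\,\rho(1-\rho)\,\frac{1+\theta}{1-\theta}.$$
For $\theta\neq0$, this differs from the equilibrium value. A particle count changes only through the two ends of its interval. At any fixed time, very long intervals therefore keep the wrong fluctuations. Repairing the count in $n$ sites takes about $\sqrt n$ edits, or $n^{-1/2}$ per site. The rate is set by the shortest length at which the initial fluctuations survive.

### 2.2 Discussion: The Relevant Length Scale

The equilibrium current is $j(\rho)=\rho(1-\rho)$, so density fluctuations travel at speed $1-2\rho$. A block of length $\ell$ has a density error of about $m(\ell)/\ell$, and a speed error of the same order. It merges with its neighbors once $t\,m(\ell)/\ell$ exceeds $\ell$. This is the balance in (1).

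That reasoning only concerns particle counts. Two configurations can have nearly equal counts in every interval and still differ at most sites. An upper bound on $\bar d$ requires exact agreement at individual sites. The next section introduces the tool that provides it.

## 3 Heights, Cuts, and Exact Agreement

### 3.1 The Basic Coupling

Each bond $(z,z+1)$ carries two independent Poisson clocks, one of rate $p$ for right jumps and one of rate $q$ for left jumps. In the *basic coupling* (Liggett, 1976), all configurations use the same clocks, which are independent of the initial data. All processes below are coupled in this way. If $\eta\le\zeta$ at every site, then $\eta_t\le\zeta_t$.

A *height function* for $\eta$ is a map $h:\mathbb Z\to\mathbb Z$ with $h(z-1)-h(z)=\eta(z)$. A right ring and a left ring on $(z,z+1)$ replace $h(z)$ by:
$$\min\{h(z-1),\,h(z+1)+1\}\quad\text{and}\quad\max\{h(z-1)-1,\,h(z+1)\},$$
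respectively. Both updates are monotone and commute with adding constants. Hence $h\le g+c$ everywhere implies $h_t\le g_t+c$ everywhere.

### 3.2 Cutting the Initial Condition

For an interval $I$, let $g^I$ be the largest height function that is at most $g$ on $I$. If $I=[a,b]$, it equals $g$ on $I$, fills all sites $z\le a$, and empties all sites $z>b$. Half-lines are treated in the same way. Write $g^I_t$ for the evolution started from $g^I$.

**Lemma 1 (Cutting).** *Let $\tau=q/p$. For a height function $g$, sites $x,y$, and $t\ge0$, define the nonnegative integers:*
$$A=g_t^{(-\infty,y]}(x)-g_t(x),\qquad B=g_t^{[y,\infty)}(x)-g_t(x).$$
*There is a constant $C$, depending only on $q$, such that for all real $k\ge1$:*
$$\mathbb P(A\ge1,\,B\ge k)+\mathbb P(A\ge k,\,B\ge1)\le C\tau^{k/2}.$$

Lemma 1 turns a rough estimate into an identity. If one half of the data produces a height that is much too large, then the other half very likely produces exactly the right height.

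### 3.3 A Two-Site Example

At time zero, $g$ is the minimum of its two halves. Right jumps preserve minima, so $\min(A,B)=0$ when $q=0$. This is the envelope property of the totally asymmetric process (Seppäläinen, 1999).

Now let $q>0$, and suppose that $y$ is empty and $y+1$ is occupied. Both sites are empty in the left half, and both are occupied in the right half. A left ring on $(y,y+1)$ lowers $g(y)$ and changes neither half, which gives $A=B=1$ at $x=y$. The envelope property thus fails. Lemma 1 shows that such failures are essentially confined to places where the two halves nearly tie.

## 4 Related Literatures

Qualitative convergence from ergodic data is due to Andjel (1981) and Mountford (2001). Bahadoran and Mountford (2006) treat more general data, and Mountford and Prabhakar (1995) prove an analogue for queues in series. Bertini, Cancrini and Posta (2021) obtain their rate for the symmetric process by viewing disagreements as two annihilating species. Janowsky (1995) and Ispolatov, Krapivsky and Redner (1995) predicted the exponent $1/3$ for two-species annihilation with drift and exclusion. Theorem 4(ii) below proves that exponent for the disagreements of the basic coupling, whose microscopic rules differ from theirs.

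Balázs and Seppäläinen (2010) proved that equilibrium currents along a characteristic have variance of order $t^{2/3}$. Lemma A1 is their upper bound; their argument is repeated to make the constant uniform in the density. Lemma 1 is a many-particle version of their geometric estimate for the label of a second-class particle, and its proof uses the transform of Gärtner (1988). Related approximate variational descriptions of ASEP appear in Aggarwal, Corwin and Hegde (2024). That paper and Quastel and Sarkar (2023) identify scaling limits of the height. Such limits do not by themselves count the sites where two configurations differ.

Comparison with equilibria of nearby densities is an established method in last-passage percolation, which corresponds to $q=0$; see Cator and Pimentel (2015). Balázs, Busani and Seppäläinen (2021) combine it with a queueing estimate to prove local stationarity in total variation. Theorem 3 follows their strategy, using Martin's (2020) queue for $q>0$. The contributions here are the comparison for general data with jumps in both directions, and the sharp transportation rates that follow from it.

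## 5 Large Time Properties

**Notation.** Write $\kappa=\min(\rho,1-\rho)$, $v=1-2\rho$, and $r_t=r_t(\mu)$. The step configuration is $\sigma(z)=\mathbf 1\{z\le0\}$. The constant $C$ may change from line to line and depends only on $q$, unless stated otherwise. The relation $a_t\asymp b_t$ means that $a_t/b_t$ is bounded away from zero and infinity for large $t$.

### 5.1 Ordering and Rates of Convergence

**Assumption 1.** *The law $\mu$ is translation invariant, with density $\rho\in(0,1)$.*

No mixing is required. If $\mu$ is ergodic, then $m(\ell)/\ell\to0$ by the ergodic theorem, so $r_t\to0$. Definition (1) and Doob's inequality give:
$$r_t(\mu)\ge t^{-1/3},\qquad r_t(\nu_\lambda)\le 2r_t(\mu)\quad\text{for every }\lambda.\tag{2}$$

**Lemma 2 (Comparison with the Step).** *Suppose Assumption 1 holds. Let $\eta\sim\mu$ have height function $h$, with $h(0)=0$. Take $t\ge1$ and $0<\delta\le\kappa$, and set $x=\lfloor vt\rfloor$ and $\bar h=tj(\rho)-\rho x$. With probability at least $1-C(r_t/\delta)^2$:*

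*(i) $|h_t(x)-\bar h|\le2\delta^2t$;*

*(ii) $\eta_t(z)\le\sigma_t(z)$ for all $z\le(v-4\delta)t$;*

*(iii) $\eta_t(z)\ge\sigma_t(z)$ for all $z\ge(v+4\delta)t$.*

The step process does not depend on $\mu$. It can therefore separate two configurations that are initially unrelated.

**Theorem 1 (Ordering).** *Let $\mu,\mu'$ satisfy Assumption 1, with densities $\rho<\rho'$ such that $\Delta=\rho'-\rho\le\min(\rho,1-\rho')$. Take any coupling of $\eta\sim\mu$ and $\eta'\sim\mu'$. For $t\ge1$ and any interval $I$ of at most $\Delta t$ sites:*
$$\mathbb P\big(\eta_t(z)>\eta'_t(z)\text{ for some }z\in I\big)\le C\,\frac{r_t(\mu)^2+r_t(\mu')^2}{\Delta^2}.$$

Applying Theorem 1 at all dyadic values of $\Delta$ gives the main result, with no logarithmic loss.

**Theorem 2 (Rate in Ornstein's Distance).** *Suppose Assumption 1 holds. For every translation invariant coupling of $\eta\sim\mu$ and $\zeta\sim\nu_\rho$, and all $t\ge1$:*
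$$\bar d(\mu_t,\nu_\rho)\le\mathbb P\big(\eta_t(0)\ne\zeta_t(0)\big)\le C\,r_t(\mu).$$

A union bound then gives agreement on windows of $o(1/r_t)$ sites. Disagreements are clustered, however, and much longer windows are free of them.

**Theorem 3 (Convergence on Growing Windows).** *Suppose Assumption 1 holds. There is $C'$, depending only on $q$ and $\rho$, such that for any coupling of $\eta\sim\mu$ and $\zeta\sim\nu_\rho$, and all $n,t\ge1$:*
$$\mathbb P\big(\eta_t(z)\neq\zeta_t(z)\text{ for some }1\le z\le n\big)\le C'\,(n\,r_t^2)^{1/3}.$$
*The same bound holds for the total variation distance between the marginals of $\mu_t$ and $\nu_\rho$ on $n$ consecutive sites.*

### 5.2 Sharpness

**Assumption 2.** *For some $H\in[1/2,1)$: (i) $m(\ell)=O(\ell^H)$; (ii) $n^{-H}S_n$ converges in distribution to a variable $Z$; (iii) the law of $Z$ differs from the corresponding limit under $\nu_\rho$, which is $\mathcal N(0,\rho(1-\rho))$ for $H=1/2$ and the point mass at zero for $H>1/2$.*

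A condition like (iii) is unavoidable, since $\mu=\nu_\rho$ gives distance zero at all times.

**Theorem 4 (Exact Rates).** *Suppose Assumption 1 holds. The constants below may depend on $\mu$.*

*(i) Under Assumption 2:*
$$\bar d(\mu_t,\nu_\rho)\asymp t^{-(1-H)/(2-H)}.$$
*Moreover, for some $M$, the total variation distance between the marginals on $\lceil Mt^{1/(2-H)}\rceil$ consecutive sites stays bounded away from zero as $t\to\infty$.*

*(ii) If $m(\ell)=O(\sqrt\ell)$, and $\eta\sim\mu$ and $\zeta\sim\nu_\rho$ are independent, then:*
$$\mathbb P\big(\eta_t(0)\ne\zeta_t(0)\big)\asymp t^{-1/3}.$$

Under Assumption 2, the basic coupling is thus optimal among all couplings, up to a constant. For $H=1/2$, Theorems 3 and 4(i) identify $t^{2/3}$ as the length on which equilibrium has been reached. Part (ii) includes the case $\mu=\nu_\rho$.

## 6 Illustrations

| Initial law | $m(\ell)$ | $\bar d(\mu_t,\nu_\rho)$ |
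|---|---|---|
| Periodic, uniformly shifted | $O(\ell^{1/2})$ | $\asymp t^{-1/3}$ |
| Irreducible two-state Markov, not i.i.d. | $O(\ell^{1/2})$ | $\asymp t^{-1/3}$ |
| Signs of fractional Gaussian noise, $1/2<H<1$ | $O(\ell^{H})$ | $\asymp t^{-(1-H)/(2-H)}$ |
| Any law with summable covariances | $O(\ell^{1/2}\log\ell)$ | $O(t^{-1/3}\log^{2/3}t)$ |

For periodic data, $S_n$ is bounded and $Z=0$. For the Markov chain, $S_n$ is a martingale plus a bounded term, so Doob's inequality controls $m$. The limiting variance is the one in Section 2.1.

For the third row, the variance of $S_n$ is of order $n^{2H}$ and $Z$ is a nondegenerate Gaussian (Taqqu, 1975). In the last two rows, the bounds on $m$ follow from the variance bounds and the maximal inequalities of Móricz (1976).

## 7 Conclusion

This paper has bounded the distance of ASEP from equilibrium in terms of the partial sums of its initial data. The bound is exact under Assumption 2. Two questions are not addressed. When the initial fluctuations already match equilibrium at the central limit scale, the true rate may be faster than Theorem 2 gives. Also, Lemma 1 relies on nearest-neighbor jumps, so longer jumps would need another argument.

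## Appendix A Preliminary Results

Take i.i.d. uniform variables $(U_z)$ on $[0,1]$, and set $\zeta^\lambda(z)=\mathbf 1\{U_z\le\lambda\}$. Let $h^\lambda$ be the height function of $\zeta^\lambda$ with $h^\lambda(0)=0$. Invariance of $\nu_\lambda$ gives $\mathbb Eh_t^\lambda(x)=tj(\lambda)-\lambda x$. The following lemmas are proved in Appendix C, without using Appendix B.

**Lemma A1.** *For all $\lambda\in[0,1]$, $t\ge1$ and $x\in\mathbb Z$:*
$$\operatorname{var}h_t^\lambda(x)\le Ct^{2/3}+|x-(1-2\lambda)t|.$$

**Lemma A2.** *Let $h$ be the height function of a translation invariant configuration of density $\rho$, with $h(0)=0$. For each integer $\ell\ge1$, there is a random $R\geq0$ such that:*
$$|h(y)+\rho y|\le R\,(\ell+|y|)\ \text{ for all }y\in\mathbb Z,\qquad \mathbb ER^2\le 32\,\ell^{-2}\,\mathbb E\max_{k\le\ell}S_k^2.$$

**Lemma A3.** *For $0<\Delta\le\kappa/2$, the basic coupling has an invariant law for pairs $\zeta^-\le\zeta^+$, with marginals $\nu_{\rho-\Delta}$ and $\nu_{\rho+\Delta}$, under which:*
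$$\mathbb P\big(\zeta^-(z)\ne\zeta^+(z)\text{ for some }1\le z\le n\big)\le C'\Delta\sqrt n\quad\text{for all }n\ge1.$$
*Here $C'$ depends only on $q$ and $\rho$.*

## Appendix B Proofs for the Main Results

**Proof of Lemma 2.** Call an event *likely* if its probability is at least $1-C(r_t/\delta)^2$. Assume $\delta\ge8r_t$, since the claim is otherwise trivial. Set:
$$s=\delta^2t,\qquad a=\lceil2\delta t\rceil,\qquad \varepsilon=1/32.$$
By (2), $s\ge(\delta/r_t)^2\ge64$ and $\delta t\ge t^{2/3}\ge1$. In particular, $a\le3\delta t$. Also, the conclusion of Lemma 1 with $k=s/2$ is likely. That lemma is applied conditionally on the initial data, a bounded number of times.

**Step 1. Two likely events.** For $\lambda\in\{\rho-\delta,\rho,\rho+\delta\}$, the mean of $h_t^\lambda(x)$ is within $1$ of $\bar h-(\lambda-\rho)^2t$. Its variance is at most $C\delta t$, by Lemma A1. Since $\delta t/s^2\le(r_t/\delta)^3$, Chebyshev's inequality shows that the following is likely:
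$$|h_t^\rho(x)-\bar h|\le\varepsilon s,\qquad |h_t^{\rho\pm\delta}(x)-(\bar h-s)|\le\varepsilon s.\tag{B.1}$$

Let $\ell$ attain the minimum in (1), so that $\ell\le\delta t$. Apply Lemma A2 to $h$ and to the three $h^\lambda$. In each case $\mathbb ER^2\le32r_t^2$, using Doob's inequality for the Bernoulli data. Thus $R\le\varepsilon\delta$ is likely, and on that event:
$$|h(y)+\rho y|\le\varepsilon(s+\delta|y|),\qquad|h^\lambda(y)+\lambda y|\le\varepsilon(s+\delta|y|)\quad\text{for all }y.\tag{B.2}$$
From now on, assume (B.1) and (B.2).

**Step 2. Lower bounds for half-lines.** Let $g$ be $h$ or $h^\rho$, and let $b\ge0$ be an integer. For $y\ge b$, (B.2) gives:
$$g(y)-h^{\rho+\delta}(y)\ge(1-2\varepsilon)\delta b-2\varepsilon s.$$
By maximality of $g^{[b,\infty)}$, the difference $g^{[b,\infty)}-h^{\rho+\delta}$ satisfies this bound on all of $\mathbb Z$. The bound persists at time $t$. The same argument compares $g^{(-\infty,-b]}$ with $h^{\rho-\delta}$. Using (B.1):
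$$\min\big\{g_t^{[b,\infty)}(x),\,g_t^{(-\infty,-b]}(x)\big\}\ge\bar h-s+(1-2\varepsilon)\delta b-3\varepsilon s.\tag{B.3}$$
For $b=a$, the right side is at least $\bar h+(1-7\varepsilon)s$.

**Step 3. The height estimate.** Take $g=h^\rho$. By (B.1) and (B.3), both $g_t^{[a,\infty)}(x)$ and $g_t^{(-\infty,-a]}(x)$ exceed $g_t(x)$ by at least $s/2$. Lemma 1, with the cut at $a$, shows that $g_t(x)=g_t^{(-\infty,a]}(x)$ is likely.

Now cut $g^{(-\infty,a]}$ at $-a$. Its halves are $g^{(-\infty,-a]}$ and $g^{[-a,a]}$. A second use of Lemma 1 shows that $g_t(x)=g_t^{[-a,a]}(x)$ is likely.

On $[-a,a]$, (B.2) gives $h\le g+8\varepsilon s$. By maximality, $h\le g^{[-a,a]}+8\varepsilon s$ everywhere. Hence the following is likely:
$$h_t(x)\le g_t(x)+8\varepsilon s\le\bar h+9\varepsilon s.\tag{B.4}$$

For the lower bound, cut $h$ at $0$. By Lemma 1, $\min(A,B)<s/2$ is likely. With (B.3) for $b=0$, this gives $h_t(x)\ge\bar h-2s$ and proves (i).

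**Step 4. Exact agreement.** By (B.3) and (B.4), both $h_t^{[a,\infty)}(x)$ and $h_t^{(-\infty,-a]}(x)$ exceed $h_t(x)$ by at least $(1-16\varepsilon)s=s/2$. Lemma 1, at the cuts $a$ and $-a$, makes the following likely:
$$h_t^{(-\infty,a]}(x)=h_t(x)=h_t^{[-a,\infty)}(x).$$

Let $\alpha$ be the configuration of $h^{(-\infty,a]}$. Since $\alpha_t\le\eta_t$, the nonnegative function $h_t^{(-\infty,a]}-h_t$ is nondecreasing in space. It vanishes at $x$, so $\eta_t=\alpha_t$ at all sites $z\le x$. Moreover, $\alpha\le\mathbf 1\{z\le a\}$. On $z\le x$, the configuration $\eta_t$ therefore lies below the process started from that step.

In the same way, on $z>x$, it lies above the process started from $\mathbf 1\{z\le-a\}$.

The joint law of $\eta$ and the clocks is translation invariant. Shift the first statement by $-a$ and the second by $a$. It is then likely that $\eta_t\le\sigma_t$ on $z\le x-a$, and that $\eta_t\ge\sigma_t$ on $z>x+a$. Since $a+1\le4\delta t$, (ii) and (iii) follow. ∎

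**Proof of Theorem 1.** Apply Lemma 2 with $\delta=\Delta/8$, using (ii) for $\eta$ and (iii) for $\eta'$. The characteristic speed of $\eta'$ is $v-2\Delta$. Outside an event of the stated probability:
$$\eta_t(z)\le\sigma_t(z)\le\eta'_t(z)\quad\text{for }(v-3\Delta/2)t\le z\le(v-\Delta/2)t.$$
This range contains at least $\lfloor\Delta t\rfloor$ sites. To cover a given interval $I$, replace $\sigma$ by a translate. Each comparison involves only one of the two initial laws, so its probability is unchanged. ∎

**Proof of Theorem 2.** The pair $(\eta_t,\zeta_t)$ is a translation invariant coupling of $\mu_t$ and $\nu_\rho$, which gives the first inequality. The densities are equal, so the two kinds of disagreement have the same probability. It suffices to bound one of them.

Write $r=r_t$. If $r>\kappa/2$, the trivial bound $2\kappa$ is enough, so assume $r\le\kappa/2$. Suppose first that $\rho\ge1/2$. Enlarge the probability space so that $\zeta=\zeta^\rho$. Let $K$ be the largest integer with $2^Kr\le\kappa/2$, and set:
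$$\lambda_k=\rho+2^kr\quad(0\le k\le K),\qquad\lambda_{K+1}=1.$$

Fix an interval $I$ of $w=\lfloor rt\rfloor$ sites. By (2), $w\ge1$ and $\sqrt w\le2rw$. Let $F_k$ be the event that $\eta_t>\zeta_t^{\lambda_k}$ somewhere in $I$. Then $F_{K+1}$ is empty. Theorem 1 and (2) give $\mathbb P(F_k)\le C4^{-k}$ for $k\le K$.

Define $N_k=\sum_{z\in I}\big(\zeta_t^{\lambda_k}(z)-\zeta_t(z)\big)\ge0$. It is a difference of two binomial variables with $w$ trials each. Its mean is at most $2^{k+1}rw$, and its standard deviation is at most $\sqrt w$.

If $k$ is the first index for which $F_k$ does not occur, then at most $N_k$ sites of $I$ have $\eta_t>\zeta_t$. By the Cauchy–Schwarz inequality:
$$\begin{aligned}
w\,\mathbb P\big(\eta_t(0)>\zeta_t(0)\big)&\le\mathbb EN_0+\sum_{k=1}^{K+1}\mathbb E\big[N_k\mathbf 1_{F_{k-1}}\big]\\
&\le rw+\sum_{k=1}^{K+1}\Big\{2^{k+1}rw\,\mathbb P(F_{k-1})+\sqrt{w\,\mathbb P(F_{k-1})}\Big\}\le Crw.
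\end{aligned}$$
If $\rho<1/2$, use the densities $\rho-2^kr$, followed by $0$, and count the sites where $\eta_t<\zeta_t$. ∎

**Proof of Theorem 3.** Let $u=nr_t^2$. Assume $u^{1/3}\le\kappa/2$, since the claim is otherwise trivial. Set $\Delta=r_tu^{-1/6}$. Then:
$$\Delta\sqrt n=(r_t/\Delta)^2=u^{1/3},\qquad \Delta\le\kappa/2,\qquad n\le r_t^{-2}\le r_tt\le\Delta t.$$

Run the invariant pair $(\zeta^-,\zeta^+)$ of Lemma A3 with the same clocks. Four applications of Theorem 1 show that both $\eta_t$ and $\zeta_t$ lie between $\zeta_t^-$ and $\zeta_t^+$ on $\{1,\dots,n\}$, except with probability $Cu^{1/3}$. By Lemma A3, these two bounds coincide there, except with probability $C'u^{1/3}$. ∎

**Proof of Theorem 4.** In part (ii), set $H=1/2$. Taking $\ell=\lceil t^{1/(2-H)}\rceil$ in (1) gives $r_t=O(t^{-(1-H)/(2-H)})$. Theorem 2 then gives both upper bounds.

**Step 1. Long counts are preserved.** Let $n=\lceil Mt^{1/(2-H)}\rceil$ and $x=\lfloor vt\rfloor$. Define $S_n(t)=\sum_{z=x+1}^{x+n}(\eta_t(z)-\rho)$. Then:
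$$S_n(t)-S_n=\big[h_t(x)-h(0)\big]-\big[h_t(x+n)-h(n)\big].$$
The two brackets have the same law. Apply Lemma 2(i) to each, with $\delta=Dr_t$ for a fixed $D$. For large $t$:
$$\mathbb P\big(|S_n(t)-S_n|>4D^2r_t^2t\big)\le C/D^2.$$
Also, $r_t^2t$ is at most a constant, independent of $M$, times $M^{-H}n^H$. Given $\varepsilon>0$, choose $D$ and then $M$ large enough that, for all large $t$:
$$\mathbb P\big(|S_n(t)-S_n|>\varepsilon n^H\big)\le\varepsilon.\tag{B.5}$$
By (2), they can be chosen so that (B.5) also holds for the sums $S_n^0(t)$ and $S_n^0$ formed from $\zeta$.

**Step 2. Part (i).** By Assumption 2, there are $c>0$ and a $1$-Lipschitz function $\varphi$, with $|\varphi|\le1$, such that for large $n$:
$$\mathbb E\varphi(n^{-H}S_n)-\mathbb E\varphi(n^{-H}S_n^0)\ge2c.$$
Taking $\varepsilon=c/3$ in (B.5) gives:
$$\mathbb E\varphi\big(n^{-H}S_n(t)\big)-\mathbb E\varphi\big(n^{-H}S_n^0\big)\ge c.$$
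The left side is at most $n^{1-H}\,\bar d(\mu_t,\nu_\rho)$. It is also at most twice the total variation distance on $n$ sites. Both lower bounds follow.

**Step 3. Part (ii).** The atoms of $S_n^0$ have mass $O(n^{-1/2})$. By independence, there is $c>0$ such that $|S_n-S_n^0|\ge c\sqrt n$ with probability at least $3/4$, for large $n$. Apply (B.5) to both processes, with $\varepsilon=\min(c/4,1/8)$. With probability at least $1/2$, they disagree at time $t$ on at least $c\sqrt n/2$ of the $n$ sites. Hence $\mathbb P(\eta_t(0)\ne\zeta_t(0))\ge c/(4\sqrt n)$, which is of order $t^{-1/3}$. ∎

## Appendix C Proofs for Lemma 1 and the Preliminary Results

**Proof of Lemma 1.** The case $q=0$ is in Section 3.3, so let $q>0$. Let $\alpha\le\gamma\le\beta$ be the configurations of $g^{(-\infty,y]}$, $g$ and $g^{[y,\infty)}$.

**Step 1. Labels and marks.** Call a site a *discrepancy* if $\alpha_t=0$ and $\beta_t=1$ there. The function $d_t=g_t^{(-\infty,y]}-g_t^{[y,\infty)}$ increases by one at each discrepancy and is constant elsewhere. Give the discrepancy at $z$ the label $d_t(z)$. Discrepancies keep their labels as they move.

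Mark a discrepancy if it is occupied in $\gamma_t$. Initially, the marked labels are exactly the positive ones. If there are finitely many discrepancies on either side, add dummy labels, marked by the same rule, which never interact.

Let $L_t(i)$ be the number of marked labels that are at most $i$. The function $g_t^{(-\infty,y]}-g_t$ increases by one at each marked discrepancy and is constant elsewhere. It vanishes far to the left, because there are bonds arbitrarily far to the left whose clocks have not rung. Therefore:
$$A=L_t(d),\qquad\text{where } d=d_t(x)=A-B.$$

**Step 2. The dynamics of the marks.** Marks pass between labels only when a clock rings on a bond joining two discrepancies. Such a ring changes neither $\alpha$ nor $\beta$. These rings can thus be generated by a separate, independent family of clocks, indexed by pairs of consecutive labels.

Let $\mathcal F$ be generated by the paths of $\alpha$ and $\beta$. Given $\mathcal F$, the marks perform an exclusion process on the labels, with rates $p$ and $q$. The bond $(i,i+1)$ is open only while those two discrepancies are adjacent. Write $o_t(i)\in\{0,1\}$ for the indicator that it is open.

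Set $f_t(i)=\mathbb E[\tau^{-L_t(i)}\mid\mathcal F]$. Checking the four mark patterns on $(i,i+1)$ gives, for almost every $t$:
$$\dot f_t(i)=o_t(i)\big[p\,f_t(i-1)+q\,f_t(i+1)-(p+q)f_t(i)\big].$$
The function $f^*(i)=1+\tau^{-i}$ is a stationary solution, and $f_0(i)=\max(1,\tau^{-i})\le f^*(i)$.

Let $\phi(t)=\sup_i\,(f_t(i)-f^*(i))_+/f^*(i)$. It is locally bounded, because $L_t(i)-L_0(i)$ is dominated by a Poisson variable of mean $qt$. The equation gives $\phi(t)\le(p+q)\int_0^t\phi$, so $\phi=0$ by Gronwall's inequality. Since $d$ is $\mathcal F$-measurable:
$$\mathbb E[\tau^{-A}\mid\mathcal F]\le1+\tau^{-d},\qquad\mathbb E[\tau^{-B}\mid\mathcal F]\le1+\tau^{d}.$$

**Step 3. Conclusion.** If $d\le-k/2$, the first inequality gives $\mathbb P(A\ge1\mid\mathcal F)\le\tau^{k/2}/(\tau^{-1}-1)$. If $d>-k/2$, the second gives $\mathbb P(B\ge k\mid\mathcal F)\le\tau^k(1+\tau^d)\le2\tau^{k/2}$. This bounds $\mathbb P(A\ge1,B\ge k)$. Exchanging $A$ and $B$ bounds the other term. ∎

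**Proof of Lemma A1.** The variance vanishes for $\lambda\in\{0,1\}$, so let $0<\lambda<1$ and $v_\lambda=1-2\lambda$. Let $Q_t$ be the position of the single disagreement between the two versions of $\zeta^\lambda$ in which the origin is filled and emptied. The following identity is known (Ferrari and Fontes, 1994; Balázs and Seppäläinen, 2007):
$$\operatorname{var}h_t^\lambda(x)=j(\lambda)\,\mathbb E|Q_t-x|.$$
Set $W=|Q_t-v_\lambda t|$ and $\Psi=\sup_\lambda j(\lambda)\,\mathbb EW$. Then $\operatorname{var}h_t^\lambda(x)\le\Psi+|x-v_\lambda t|$, and it suffices to show $\Psi\le Ct^{2/3}$.

The number of jumps of $Q$ is dominated by a Poisson variable of mean $2(p+q)t$. Hence, for some $C_1$ depending only on $q$:
$$\mathbb EW\le C_1t,\qquad\mathbb E(W-C_1t)_+\le C.\tag{C.1}$$
In particular, $\Psi$ is finite.

**Step 1. A tail bound.** Let $y_0=Mt^{2/3}$, with $M\ge4$, and $y_1=2t\min(\lambda,1-\lambda)$. For $y\in[y_0,y_1]$, set:
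$$\delta=y/(2t),\qquad s=\delta^2t\ge4,\qquad x=\lfloor v_\lambda t-y\rfloor.$$

Start the disagreement at site $1$, so that its position has the law of $Q_t+1$. Let $g$ be the height function of $\zeta^\lambda$ with site $1$ filled, with $g(0)=0$. Cut $g$ at $0$, and define $A,B$ as in Lemma 1.

The version with site $1$ empty lies between the configurations of $g^{(-\infty,0]}$ and $g$. If the disagreement is at or to the left of $x$ at time $t$, it follows that $A\ge1$.

Next, $g\le h^\lambda$ everywhere, and $g\ge h^{\lambda+\delta}-1$ on $[0,\infty)$. Therefore:
$$B\ge h_t^{\lambda+\delta}(x)-h_t^\lambda(x)-1.$$
The difference of heights has mean at least $s$, and variance at most $C(\Psi+y)$. Chebyshev's inequality gives $\mathbb P(B<s/4)\le C(\Psi+y)/s^2$. With Lemma 1, this bounds the left tail of $Q_t$. Exchanging particles and holes and reflecting space gives the right tail. Thus:
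$$\mathbb P(W\ge y+1)\le G(y):=C(\Psi+y)\,t^2y^{-4},\qquad y_0\le y\le y_1.$$

**Step 2. Closing the bound.** Note that $j(\lambda)t\le y_1$. If $y_1\le y_0$, then (C.1) gives $j(\lambda)\mathbb EW\le C_1y_0$. Otherwise:
$$\mathbb EW\le y_0+1+\int_{y_0}^\infty G(y)\,dy+C_1t\,G(y_1)+C.$$
Since $yG(y)$ is decreasing, $j(\lambda)\,t\,G(y_1)\le y_0G(y_0)$. In both cases:
$$j(\lambda)\,\mathbb EW\le Cy_0+C(\Psi+y_0)M^{-3},$$
with $C$ independent of $M$ and $\lambda$. Take the supremum over $\lambda$, and choose $M$ with $CM^{-3}\le1/2$. ∎

**Proof of Lemma A2.** For $i\in\mathbb Z$, let:
$$V_i=\max_{1\le k\le\ell}\Big|\sum_{z=i\ell+1}^{i\ell+k}(\eta(z)-\rho)\Big|.$$
This sequence is stationary. Let $V^+=\sup_{n\ge1}n^{-1}\sum_{i=0}^{n-1}V_i$ and $V^-=\sup_{n\ge1}n^{-1}\sum_{i=1}^{n}V_{-i}$. The $L^2$ maximal ergodic inequality gives $\mathbb E(V^\pm)^2\le4\,\mathbb EV_0^2$.

The sites between $0$ and $y$ meet $\lceil|y|/\ell\rceil$ blocks, and block $i$ contributes at most $2V_i$ to $|h(y)+\rho y|$. Take $R=2\max(V^+,V^-)/\ell$. ∎

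**Proof of Lemma A3.** Set $\lambda^\pm=\rho\pm\Delta$. The invariant law is the two-type measure of Martin (2020), which has the following description.

Run a stationary queue along the sites, from right to left. At each site, independently, an arrival occurs with probability $\lambda^-$ and a service with probability $\lambda^+$.

- An arrival alone lengthens the queue by one.
- A service alone, at queue length $k$, is *unused* with probability $\tau^k$, where $0^0=1$. Otherwise it shortens the queue by one.
- In the remaining cases the length is unchanged.

Let $\zeta^+$ indicate the services, and $\zeta^-$ the services that are not unused. This pair is invariant under the basic coupling and has marginals $\nu_{\lambda^\pm}$.

The queue is a birth and death chain. Its stationary law is:
$$\pi(k)\propto\frac{\theta^k}{\prod_{i=1}^k(1-\tau^i)},\qquad\theta=\frac{\lambda^-(1-\lambda^+)}{\lambda^+(1-\lambda^-)}.$$
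The products are bounded away from zero, so $\pi(k)\le C(1-\theta)\le C'\Delta$ for all $k$.

Let $K_0$ be the queue length on entering the window. Let $D\ge0$ be the largest excess of services over arrivals along an initial part of the window. It is independent of $K_0$, and $\mathbb ED\le2\Delta n+2\sqrt n$ by Doob's inequality. The queue length stays at least $K_0-D$ throughout the window.

Separate the unused services according to whether the queue length exceeds $\sqrt n$. The probability that the window contains one is at most:
$$\mathbb P\big(K_0\le D+\sqrt n\big)+n\sum_{k>\sqrt n}\pi(k)\tau^k\le C'\Delta\big(\Delta n+\sqrt n\big).$$
This proves the claim when $\Delta\sqrt n\le1$. The other case is trivial. ∎
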